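\documentclass{amsart}
\usepackage{amssymb}\usepackage{amsmath}
\def\Tr{\operatorname{Tr}}
\def\dist{\operatorname{dist}}
\def\RR{\mathbb{R}}\def\PP{\mathbb{P}}\def\EE{\mathbb{E}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\makeatletter
\renewcommand{\theequation}{\thesection.\alph{equation}}
\@addtoreset{equation}{section}
\makeatother

\begin{document}
\title[Heat trace asymptotics and rectifiability]
{Heat trace asymptotics and\\ rectifiability of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a converse to the two term asymptotics of the Dirichlet heat trace: the classical
boundary term forces the boundary to be rectifiable. This follows from a lower bound for the
boundary term which is valid for every open set of finite volume. Under mild density conditions
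we determine exactly which domains obey the two term formulas for the heat trace, with or
without singular weights, and for Riesz means. We also characterize uniform rectifiability by
the heat kernel on the diagonal.
\end{abstract}
\maketitle

\section{Introduction}\label{sect-1}
\subsection{Motivation}
For a smooth domain, the second term in the small time expansion of the Dirichlet heat trace
is a universal multiple of the area of the boundary. Van den Berg, Gilkey, Kirsten and Seeley
\cite{BGKS} examined the layer which produces this term by inserting weights that blow up like
a power of the distance to the boundary. Their leading boundary coefficient records the fact
that, seen from nearby, the boundary acts on the heat kernel as a hyperplane does.

It is natural to ask for which domains this is so. Much work has gone into weakening the
sufficient conditions. We show that there is also a necessary condition, namely
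rectifiability, and that in a large class of domains the two conditions meet. In that class,
once the area of the boundary is given, one can hear whether the boundary is a rectifiable
hypersurface with the domain on one side of it.

\subsection{The heat equation}\label{sect-1.2}
Let $m\ge2$, let $n:=m-1$, and let $\Omega$ be a nonempty proper open subset of $\RR^m$. Let
$\delta(x):=\dist(x,\RR^m\setminus\Omega)$. We write $|\cdot|$ for Lebesgue measure, $\omega_k$
for the volume of the unit ball of $\RR^k$, and $\sigma$ for $n$ dimensional Hausdorff measure,
normalized to agree with Lebesgue measure on hyperplanes. Let $\Delta_\Omega\ge0$ be the
Laplacian with form domain $H_0^1(\Omega)$ and let $p_\Omega(x,\tilde x;t)$ be its heat kernel.
The effect of the boundary is measured by the functions
$$
q(x,t):=1-(4\pi t)^{m/2}p_\Omega(x,x;t),\qquad
u(x,t):=1-\int_\Omega p_\Omega(x,\tilde x;t)d\tilde x,
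$$
which take values in $[0,1]$. For a half space, $q(x,t)=e^{-\delta(x)^2/t}$.

Suppose $|\Omega|<\infty$. Then $\Delta_\Omega$ has a discrete spectral resolution
$\{\phi_i,\lambda_i\}$. Set
$$
\beta_Z(t):=\frac2{\sqrt{\pi t}}\int_\Omega q(x,t)dx,\qquad
\beta_Q(t):=\frac{\sqrt\pi}{2\sqrt t}\int_\Omega u(x,t)dx\,.
$$
The heat trace and the heat content are then given by
\begin{align}
\Tr_{L^2}(e^{-t\Delta_\Omega})&=(4\pi t)^{-m/2}|\Omega|-\tfrac14(4\pi t)^{-n/2}\beta_Z(t),
\label{eqn-1.a}\\
\int_\Omega e^{-t\Delta_\Omega}1\,dx&=|\Omega|-2\sqrt{t/\pi}\,\beta_Q(t)\,.\nonumber
\end{align}
Since $q\to0$ pointwise as $t\downarrow0$, the spectrum determines $|\Omega|$ and hence
$\beta_Z$.

\subsection{Heat trace asymptotics in the Lipschitz setting}\label{sect-1.3}
Put
$$
\kappa_\alpha:=\tfrac12\Gamma\left(\tfrac{1-\alpha}2\right),\qquad
L_{\gamma,k}:=\frac{\Gamma(\gamma+1)}{(4\pi)^{k/2}\Gamma(\gamma+1+k/2)}\,.
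$$
We shall be concerned with the following formulas, in which $t\downarrow0$ and
$\lambda\to\infty$:
\begin{align}
&\beta_Z(t)=\sigma(\partial\Omega)+o(1),\label{eqn-1.b}\\
&\sum_i(\lambda-\lambda_i)_+^\gamma=L_{\gamma,m}|\Omega|\lambda^{\gamma+m/2}
-\tfrac14L_{\gamma,n}\{\sigma(\partial\Omega)+o(1)\}\lambda^{\gamma+n/2},\label{eqn-1.c}\\
&(4\pi t)^{m/2}\Tr_{L^2}(F\delta^{-\alpha}e^{-t\Delta_\Omega})
=\int_\Omega F\delta^{-\alpha}dx
-\kappa_\alpha t^{\frac{1-\alpha}2}\Big\{\int_{\partial\Omega}Fd\sigma+o(1)\Big\}.
\label{eqn-1.d}
\end{align}

For smooth data and $\operatorname{Re}(\alpha)<1$, Equation (\ref{eqn-1.d}) is the beginning
of the expansion in \cite{BGKS}. Brown \cite{Br} established Equation (\ref{eqn-1.b}) for
bounded Lipschitz domains. Frank and Larson \cite{FL20,FL} established Equation
(\ref{eqn-1.c}) for these domains and all $\gamma>0$. With $\gamma=0$, Equation
(\ref{eqn-1.c}) is Weyl's conjectured formula for the counting function \cite{Iv}. Since
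$$
\Tr_{L^2}(e^{-t\Delta_\Omega})=\frac{t^{\gamma+1}}{\Gamma(\gamma+1)}
\int_0^\infty e^{-t\lambda}\sum_i(\lambda-\lambda_i)_+^\gamma\,d\lambda,
$$
Equation (\ref{eqn-1.c}) for any one $\gamma\ge0$ implies Equation (\ref{eqn-1.b}).

For irregular boundaries, Brossard and Carmona \cite{BC} showed that Hausdorff dimension does
not determine the order of the boundary term. The earlier converse results known to us concern
different questions. Zhou \cite{Zh} shows that the spectrum detects analyticity among smooth
strictly convex plane domains. David and Mayboroda \cite{DM} characterize uniform
rectifiability by pointwise approximation of the Green function.

\subsection{Geometry near the boundary}\label{sect-1.4}
We divide $\partial\Omega$ into three Borel sets according to the Lebesgue density of
$\Omega$:
\begin{align*}
\partial_0\Omega&:=\{y\in\partial\Omega:\Omega\text{ has density }0\text{ at }y\},\\
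\partial_2\Omega&:=\{y\in\partial\Omega:\Omega\text{ has density }1\text{ at }y\},\\
\partial_1\Omega&:=\partial\Omega\setminus(\partial_0\Omega\cup\partial_2\Omega)\,.
\end{align*}
On a smooth piece of the boundary, the subscript counts the sides occupied by $\Omega$. A set
is {\it rectifiable} if countably many $C^1$ hypersurfaces cover $\sigma$-almost all of it.
One says that $\Omega$ has {\it finite perimeter} if the distributional gradient
$D\one_\Omega$ is a finite measure. We shall use the following results of De Giorgi and
Federer; see \cite[Theorems 3.59 and 3.61, Proposition 3.62]{AFP}.

\begin{theorem}\label{thm-1.1}
Let $\Omega$ be open with $|\Omega|<\infty$.
\begin{enumerate}
\item If $\sigma(\partial\Omega)<\infty$, then $\Omega$ has finite perimeter.
\item If $\Omega$ has finite perimeter, then $\partial_1\Omega$ is rectifiable and
$|D\one_\Omega|$ is the restriction of $\sigma$ to $\partial_1\Omega$.
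\item If $\Omega$ has finite perimeter, then for $\sigma$-almost every
$y\in\partial_1\Omega$ there is a unit vector $N$ with the following properties. As
$\eps\downarrow0$, the set $(\Omega-y)/\eps$ converges in $L^1_{\operatorname{loc}}$ to
$H:=\{z:z\cdot N>0\}$, and the restriction of $\sigma$ to $(\partial_1\Omega-y)/\eps$
converges vaguely to its restriction to $\partial H$.
\end{enumerate}
\end{theorem}

This theory says nothing about $\partial_2\Omega$, which the function
$\one_\Omega\in L^1$ does not see.

\begin{example}\label{exm-1.2}
\rm Let $K$ be a compact subset of a ball $D$ with $\sigma(K)<\infty$, and let
$\Omega=D\setminus K$. Then $\partial_1\Omega=\partial D$ and $\partial_2\Omega=K$. The set
$K$ can be purely unrectifiable; in the plane one may take the four corner Cantor set.
\end{example}

\subsection{The boundary term for an arbitrary open set}\label{sect-1.5}
Our basic result assumes nothing about the boundary. Either side of each inequality may be
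infinite.

\begin{theorem}\label{thm-1.3}
Let $\Omega\subset\RR^m$ be open with $|\Omega|<\infty$. Then:
\begin{enumerate}
\item $\displaystyle\liminf_{t\downarrow0}\beta_Z(t)\ge\sigma(\partial_1\Omega)
+\frac4\pi\,\sigma(\partial_2\Omega)$.
\item $\displaystyle\liminf_{t\downarrow0}\beta_Q(t)\ge\sigma(\partial_1\Omega)
+2\,\sigma(\partial_2\Omega)$.
\item If either lower limit is finite, then $\Omega$ has finite perimeter.
\end{enumerate}
\end{theorem}

Both constants in Assertion (2) are optimal, since equality holds for a ball with a concentric
sphere removed. Assertion (1) is a statement about the spectrum. For instance, an open set of
finite volume which is isospectral to a bounded Lipschitz domain $D$ has finite perimeter and
satisfies $\sigma(\partial\Omega\setminus\partial_0\Omega)\le\sigma(\partial D)$.

The essential feature of Assertion (1) is that $4/\pi>1$. However irregular
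$\partial_2\Omega$ may be, it contributes strictly more per unit of Hausdorff measure than
a smooth wall does. This yields the converse to the two term formula.

\begin{theorem}\label{thm-1.4}
Let $\Omega\subset\RR^m$ be open with $|\Omega|<\infty$, $\sigma(\partial\Omega)<\infty$, and
$\sigma(\partial_0\Omega)=0$. Then $\partial\Omega$ is rectifiable outside a set of measure
$$
\sigma(\partial_2\Omega)\le\frac\pi{4-\pi}
\Big\{\liminf_{t\downarrow0}\beta_Z(t)-\sigma(\partial\Omega)\Big\}\,.
$$
In particular, if Equation (\ref{eqn-1.b}) holds along some sequence of times, or if Equation
(\ref{eqn-1.c}) holds for some $\gamma\ge0$, then $\partial\Omega$ is rectifiable and $\Omega$
has density $\frac12$ at $\sigma$-almost every boundary point.
\end{theorem}

\subsection{Heat trace asymptotics in the rectifiable setting}\label{sect-1.6}
Now let $\Omega$ be bounded, with diameter $d$. We call $\partial\Omega$ {\it lower regular}
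if there is $c>0$ with
$$
\sigma(\partial\Omega\cap B(y,r))\ge cr^n\quad\text{for}\quad y\in\partial\Omega,\ 0<r\le d\,.
$$
In the plane this is automatic if $\partial\Omega$ has finitely many components, none of which
is a point.

\begin{theorem}\label{thm-1.5}
Let $\Omega\subset\RR^m$ be open and bounded. Assume that $\partial\Omega$ is lower regular,
that $\sigma(\partial\Omega)<\infty$, and that $\sigma(\partial_0\Omega)=0$. The following are
equivalent:
\begin{enumerate}
\item $\partial\Omega$ is rectifiable and $\Omega$ has density $\frac12$ at $\sigma$-almost
every boundary point.
\item The heat trace formula (\ref{eqn-1.b}) holds.
\item The weighted formula (\ref{eqn-1.d}) holds for all $F\in C(\overline\Omega)$ and all
$\alpha\in\mathbb C$ with $\operatorname{Re}(\alpha)<1$.
\item The Riesz mean formula (\ref{eqn-1.c}) holds for some $\gamma>0$.
\item The Riesz mean formula (\ref{eqn-1.c}) holds for all $\gamma>0$.
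\item The heat content satisfies $\beta_Q(t)\to\sigma(\partial\Omega)$ as $t\downarrow0$.
\end{enumerate}
\end{theorem}

Thus the Dirichlet results of Brown and of Frank and Larson extend to one sided rectifiable
boundaries, which need not be graphs locally, and to no other domain in this class.

\subsection{Uniform rectifiability}\label{sect-1.7}
There is also a scale invariant statement, which involves the critical weight $\delta^{-1}$.
We call a bounded open set $\Omega$ {\it admissible} if there is $C_0\ge1$ so that for all
$y\in\partial\Omega$ and $0<r\le d$,
$$
C_0^{-1}r^n\le\sigma(\partial\Omega\cap B(y,r))\le C_0r^n
\quad\text{and}\quad\sup_{B(y,r)}\delta\ge C_0^{-1}r\,.
$$
These are Ahlfors regularity and the interior corkscrew condition. No connectivity is assumed.
Following David and Semmes \cite{DS}, $\partial\Omega$ is {\it uniformly rectifiable} if a
fixed proportion of each set $\partial\Omega\cap B(y,r)$ lies in the image of a ball of radius
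$r$ in $\RR^n$ under a map with a fixed Lipschitz constant.

Given a continuous function $\Phi$ on $[1,2]$, put
$$
h_\Phi(x):=\max_{1\le s\le2}\left|q(x,s\delta(x)^2)-\Phi(s)\right|\,.
$$
We say that $\Phi$ is a {\it boundary profile} of $\Omega$ if for each $\eta>0$ there is
$C_\eta$ with
\begin{equation}\label{eqn-1.e}
\int_{\{x\in\Omega\cap B(y,R)\,:\,h_\Phi(x)>\eta\}}\frac{dx}{\delta(x)}\le C_\eta R^n
\quad\text{for}\quad y\in\partial\Omega,\ R>0\,.
\end{equation}
The integral of $\delta^{-1}$ over all of $\Omega\cap B(y,R)$ diverges, so this says that
$h_\Phi$ is small at most places and scales.

\begin{theorem}\label{thm-1.6}
Let $\Omega$ be admissible. The following are equivalent:
\begin{enumerate}
\item $\partial\Omega$ is uniformly rectifiable.
\item $\Phi(s)=e^{-1/s}$ is a boundary profile of $\Omega$.
\item $\Omega$ has some boundary profile.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmk-1.7}
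\rm We do not know whether $4/\pi$ can be replaced by $2$ in Theorem \ref{thm-1.3} (1). For
the counting function, $\gamma=0$, we prove only that rectifiability is necessary. We do not
treat the range $1\le\operatorname{Re}(\alpha)<3$ of \cite{BGKS}, which depends on the rate at
which $p_\Omega$ vanishes at the boundary.
\end{remark}

The paper is organized as follows. In Section \ref{sect-2} we use Brownian motion to prove
Theorems \ref{thm-1.3} and \ref{thm-1.4}. In Section \ref{sect-3} we prove Theorem
\ref{thm-1.5} by blowing up the domain at almost every boundary point. In Section \ref{sect-4}
we prove Theorem \ref{thm-1.6} by compactness and a rigidity property of the half space.

\section{The probabilistic method}\label{sect-2}
Let $G_t(z):=(4\pi t)^{-m/2}e^{-|z|^2/4t}$. Let $W$ be Brownian motion starting at $0$ with
transition density $G_t$, and let $b(s):=W(s)-sW(1)$, $0\le s\le1$, be the Brownian loop. For
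any open set $\Omega$ and $x\in\Omega$, one has the classical representations \cite{Si}
\begin{equation}\label{eqn-2.a}
\begin{aligned}
q(x,t)&=\PP\{x+\sqrt t\,b(s)\notin\Omega\text{ for some }s\in[0,1]\},\\
u(x,t)&=\PP\{x+\sqrt t\,W(s)\notin\Omega\text{ for some }s\in[0,1]\}\,.
\end{aligned}
\end{equation}
If $e$ is a unit vector and $r\ge0$, the reflection principle gives
\begin{equation}\label{eqn-2.b}
\PP\{\max_{[0,1]}e\cdot b\ge r\}=e^{-r^2},\qquad
\PP\{\max_{[0,1]}e\cdot W\ge r\}=\operatorname{erfc}(r/2)\,.
\end{equation}

We treat the heat trace and the heat content together. Let $(w,X,a,\beta)$ stand for
$$(q,\,b,\,\sqrt\pi/2,\,\beta_Z)\quad\text{or}\quad(u,\,W,\,2/\sqrt\pi,\,\beta_Q)\,.$$
By Equation (\ref{eqn-2.b}), $a=\EE\max_{[0,1]}e\cdot X$ in both cases. The measure
$$d\nu_t:=(a\sqrt t)^{-1}\one_\Omega(x)w(x,t)dx$$
has total mass $\beta(t)$. In proving Theorem \ref{thm-1.3} we may assume that
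$\liminf\beta(t)<\infty$. Choose $t_k\downarrow0$ along which the lower limit is attained and
along which $\nu_{t_k}$ converges vaguely to a measure $\nu$. Then
\begin{equation}\label{eqn-2.c}
\nu(\RR^m)\le\liminf_{t\downarrow0}\beta(t)\,.
\end{equation}

We first deal with $\partial_1\Omega$. That the free heat flow detects the perimeter is well
known \cite{MPPP}, and the next lemma is close to the results on dilation volumes in
\cite{KR}.

\begin{lemma}\label{lem-2.1}
$\Omega$ has finite perimeter and $|D\one_\Omega|\le\nu$.
\end{lemma}

\begin{proof}
Fix a unit vector $e$. Let $v$ be the position of $X$ at the first time when $e\cdot X$
attains its maximum over $[0,1]$. Then $\EE|v|<\infty$. The law of $v$ is invariant under the
orthogonal maps fixing $e$, so $\EE v=ae$. By Equation (\ref{eqn-2.a}),
$$\one_\Omega(x)w(x,t)\ge\EE\{\one_\Omega(x)-\one_\Omega(x+\sqrt t\,v)\}\,.$$
For $0\le\varphi\in C_0^\infty(\RR^m)$ we therefore have, as $t\downarrow0$,
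$$
\int\varphi\,d\nu_t\ge\frac1{a\sqrt t}\,\EE\int_\Omega\{\varphi(x)-\varphi(x-\sqrt t\,v)\}dx
\longrightarrow\int_\Omega e\cdot\nabla\varphi\,dx\,.
$$
Applying this to $\pm e$ shows that $\nu\pm e\cdot D\one_\Omega$ are nonnegative
distributions. Hence $D\one_\Omega=g\nu$ for a vector field $g$, and $|e\cdot g|\le1$ holds
$\nu$-almost everywhere. Let $e$ run through a countable dense set to obtain $|g|\le1$.
\end{proof}

To deal with $\partial_2\Omega$, we use the fact that on small scales Hausdorff measure is
essentially never more concentrated than it is on a hyperplane.

\begin{lemma}\label{lem-2.2}
Let $A\subset\RR^m$ be Borel, let $0\le\ell<\sigma(A)$, and let $\eps>0$. There are
$\tau_0>0$ and a compact set $K\subset A$ with $\ell<\sigma(K)<\infty$ so that the restriction
$\mu$ of $\sigma$ to $K$ satisfies
\begin{equation}\label{eqn-2.d}
(G_\tau*\mu)(z)\le(1+\eps)(4\pi\tau)^{-1/2}
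\quad\text{for}\quad z\in\RR^m,\ 0<\tau\le\tau_0\,.
\end{equation}
\end{lemma}

\begin{proof}
There is a compact set $K_0\subset A$ with $\ell<\sigma(K_0)<\infty$. This is inner regularity
if $\sigma(A)<\infty$, and it is the theorem of Besicovitch and Davies \cite{Da} otherwise.
For $j\ge1$, let $K_j$ be the compact set obtained from $K_0$ by removing all open balls
$B(z,r)$ with $r\le1/j$ and
$$\sigma(K_0\cap B(z,r))>(1+\tfrac\eps2)\omega_nr^n\,.$$
The upper convex density theorem \cite[Theorem 2.3]{Fa} states that for $\sigma$-almost every
$y\in K_0$, the upper limit of
$\sigma(K_0\cap U)/\{\omega_n(\frac12\operatorname{diam}U)^n\}$ over convex sets $U\ni y$
shrinking to $y$ is $1$. Consequently $\sigma(K_j)\uparrow\sigma(K_0)$. Take $K=K_j$ with
$\sigma(K_j)>\ell$. Then $\mu(B(z,r))\le(1+\frac\eps2)\omega_nr^n$ for all $z$ and all
$r\le1/j$. Regard $G_\tau$ as a decreasing function of the radius. We find that
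$$
(G_\tau*\mu)(z)=-\int_0^\infty\mu(B(z,r))G_\tau^\prime(r)dr
\le(1+\tfrac\eps2)\int_{\RR^n}G_\tau+\sigma(K)G_\tau(1/j)\,.
$$
The integral over $\RR^n$ is $(4\pi\tau)^{-1/2}$, and the last term tends to $0$ with $\tau$.
\end{proof}

Estimating a hitting probability by moments of an occupation time is a standard device, and
Brownian motion was applied to irregular drums in \cite{BC}. What matters here is the value of
the constants.

\begin{lemma}\label{lem-2.3}
Let $K\subset\partial_2\Omega$ be as in Lemma \ref{lem-2.2}.
\begin{enumerate}
\item For the heat trace, $(1+\eps)\nu(K)\ge\frac4\pi\sigma(K)$.
\item For the heat content, $(1+\eps)\nu(K)\ge2\sigma(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be continuous and compactly supported, with $0\le\varphi\le1$ and with
$\varphi=1$ near $K$. Since $\nu(K)$ is the infimum of $\int\varphi\,d\nu$ over such
functions, it suffices to bound this integral from below. Put $\psi:=\varphi\one_\Omega$.
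Every point of $K$ is a point of density $1$ for $\Omega$. Thus $G_\tau*\psi\to1$ boundedly on
$K$, and
\begin{equation}\label{eqn-2.e}
I(\tau):=\int(G_\tau*\psi)d\mu\longrightarrow\sigma(K)\quad\text{as}\quad\tau\downarrow0\,.
\end{equation}

Let $K_\rho$ be the closed $\rho$-neighborhood of $K$. Let $\mu_\rho$ be the convolution of
$\mu$ with a smooth probability density supported in $B(0,\rho)$. This is a smooth function
supported in $K_\rho$, and it also satisfies Equation (\ref{eqn-2.d}). Fix $t\le\tau_0$ and
let $w_\rho(x)$ be the probability that the path $x+\sqrt tX([0,1])$ meets $K_\rho$. The path
is compact and $K\cap\Omega=\emptyset$. Hence
\begin{equation}\label{eqn-2.f}
\lim_{\rho\downarrow0}\int\psi w_\rho\,dx\le\int\psi(x)w(x,t)dx
=a\sqrt t\int\varphi\,d\nu_t\,.
\end{equation}

To prove Assertion (1), consider the occupation time
$$S(x):=\int_0^1\mu_\rho(x+\sqrt t\,b(s))ds\,.$$
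It vanishes unless the loop meets $K_\rho$. The Cauchy--Schwarz inequality, applied jointly in
$x$ and in the loop, gives
\begin{equation}\label{eqn-2.g}
\Big(\int\psi\,\EE S\,dx\Big)^2\le\int\psi w_\rho\,dx\cdot\int_{\RR^m}\EE S^2dx\,.
\end{equation}
Set $\tau(\theta):=t\theta(1-\theta)$. The increment $\sqrt t\{b(s)-b(s^\prime)\}$ has density
$G_{\tau(|s-s^\prime|)}$. We use Equation (\ref{eqn-2.d}) and the symmetry
$\tau(\theta)=\tau(1-\theta)$ to compute
\begin{align*}
\int_{\RR^m}\EE S^2dx
&=\int_0^1\!\int_0^1\!\int_{\RR^m}\mu_\rho\cdot(G_{\tau(|s-s^\prime|)}*\mu_\rho)
\,dx\,ds\,ds^\prime\\
&\le(1+\eps)\sigma(K)\int_0^1\frac{d\theta}{\sqrt{4\pi t\theta(1-\theta)}}
=(1+\eps)\sigma(K)\frac{\sqrt\pi}{2\sqrt t}\,.
\end{align*}
On the other hand, $\int\psi\,\EE S\,dx\to\int_0^1I(\tau(s))ds$ as $\rho\downarrow0$.
Equations (\ref{eqn-2.f}) and (\ref{eqn-2.g}), with $a=\sqrt\pi/2$, now yield
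$$
\Big(\int_0^1I(\tau(s))ds\Big)^2\le(1+\eps)\frac\pi4\,\sigma(K)\int\varphi\,d\nu_t\,.
$$
Take $t=t_k\downarrow0$. By Equation (\ref{eqn-2.e}), the left side tends to $\sigma(K)^2$.
Assertion (1) follows.

To prove Assertion (2), we weight the occupation time. Put
$$
f(s):=\frac2{\sqrt{\pi(1-s)}},\qquad
S(x):=\sqrt t\int_0^1f(s)\mu_\rho(x+\sqrt t\,W(s))ds\,.
$$
Let $T$ be the first time at which $x+\sqrt t\,W$ meets $K_\rho$. Then $S=0$ unless $T<1$. If
$T<1$, the strong Markov property and Equation (\ref{eqn-2.d}) bound the conditional
expectation of $S$ at time $T$ by
$$
(1+\eps)\int_T^1\frac{f(s)\,ds}{\sqrt{4\pi(s-T)}}=1+\eps\,.
$$
Thus $\EE S(x)\le(1+\eps)w_\rho(x)$. Integrate against $\psi$ and let $\rho\downarrow0$ to get
$$
\int_0^1f(s)I(ts)ds\le(1+\eps)\frac2{\sqrt\pi}\int\varphi\,d\nu_t\,.
$$
As $t=t_k\downarrow0$, the left side tends to $4\sigma(K)/\sqrt\pi$. This gives Assertion (2).
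\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.3}]
Lemma \ref{lem-2.1} gives Assertion (3). Together with Theorem \ref{thm-1.1} (2), it also
gives $\nu(\partial_1\Omega)\ge\sigma(\partial_1\Omega)$. If $\sigma(\partial_2\Omega)>0$,
apply Lemmas \ref{lem-2.2} and \ref{lem-2.3} with $A=\partial_2\Omega$, and let
$\ell\uparrow\sigma(A)$ and $\eps\downarrow0$. This shows that $\nu(\partial_2\Omega)$ is at
least $\frac4\pi\sigma(\partial_2\Omega)$ for the heat trace and at least
$2\sigma(\partial_2\Omega)$ for the heat content. The sets $\partial_1\Omega$ and
$\partial_2\Omega$ are disjoint, so Equation (\ref{eqn-2.c}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1.4}]
We have $\sigma(\partial\Omega)=\sigma(\partial_1\Omega)+\sigma(\partial_2\Omega)$. Subtract
this from Theorem \ref{thm-1.3} (1) to obtain the stated inequality. By Theorem \ref{thm-1.1},
$\partial_1\Omega$ is rectifiable and $\Omega$ has density $\frac12$ at almost all of its
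points. We saw in Section \ref{sect-1.3} that Equation (\ref{eqn-1.c}) implies Equation
(\ref{eqn-1.b}).
\end{proof}

\section{The proof of Theorem \ref{thm-1.5}}\label{sect-3}
Each of Assertions (3), (4) and (5) implies Assertion (2), and Assertion (2) implies Assertion
(1) by Theorem \ref{thm-1.4}. Assertion (6) forces $\sigma(\partial_2\Omega)=0$ by Theorem
\ref{thm-1.3} (2), and so it too implies Assertion (1). For the rest of this section we assume
Assertion (1). Thus $\sigma(\partial\Omega\setminus\partial_1\Omega)=0$.

\begin{lemma}\label{lem-3.1}
For $\sigma$-almost every $y\in\partial\Omega$ there is a unit vector $N$ so that the
following hold as $\eps\downarrow0$, for all $z\in\RR^m$ and $s>0$. Put $x=y+\eps z$ and
$r=z\cdot N$.
\begin{enumerate}
\item If $r<0$, then $x\notin\Omega$ for small $\eps$.
\item If $r>0$, then $\delta(x)/\eps\to r$, $q(x,s\eps^2)\to e^{-r^2/s}$, and
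$u(x,\eps^2)\to\operatorname{erfc}(r/2)$.
\item If $A>|r|$, then
$\eps^{-n}\sigma(\partial\Omega\cap B(x,A\eps))\to\omega_n(A^2-r^2)^{n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $y$, $N$ and $H$ as in Theorem \ref{thm-1.1} (3), and put $\Omega_\eps=(\Omega-y)/\eps$.
The restriction of $\sigma$ to $\partial\Omega_\eps$ converges vaguely to its restriction to
$\partial H$. This gives Assertion (3). By lower regularity, any limit of points of
$\partial\Omega_\eps$ lies in the support of the limit measure. So a closed ball disjoint from
$\partial H$ misses $\partial\Omega_\eps$ for small $\eps$. It then lies either in
$\Omega_\eps$ or in the complement, and the convergence in $L^1_{\operatorname{loc}}$ decides
which. Therefore compact subsets of $H$ eventually lie in $\Omega_\eps$, and compact subsets
of $-H$ eventually miss $\Omega_\eps$. This proves Assertion (1) and the statement about
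$\delta$. Almost surely, a Brownian path or loop starting in $H$ either stays in a compact
subset of $H$ or enters $-H$. The remaining statements now follow from Equations
(\ref{eqn-2.a}) and (\ref{eqn-2.b}).
\end{proof}

Next we pass from pointwise limits to integrals. Lower regularity plays the same role here as
in the study of Minkowski content \cite[Theorem 2.104]{AFP}.

\begin{lemma}\label{lem-3.2}
Let $f_\eps$ be measurable functions on $\Omega$ with $|f_\eps|\le g(\delta/\eps)$, where $g$
is nonincreasing and integrable on $(0,\infty)$. Let $f$ be continuous on
$\partial\Omega\times(0,\infty)$. Suppose that $f_\eps(y+\eps z)\to f(y,z\cdot N)$ for $y$ as
in Lemma \ref{lem-3.1} and $z\cdot N>0$. Then
$$
\lim_{\eps\downarrow0}\frac1\eps\int_\Omega f_\eps\,dx
=\int_{\partial\Omega}\int_0^\infty f(y,r)\,dr\,d\sigma(y)\,.
$$
\end{lemma}

\begin{proof}
If $x\in\Omega$ and $\delta(x)\le r\le d$, then
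$\sigma(\partial\Omega\cap B(x,2r))\ge cr^n$. Integrating in $x$ gives
$|\{x\in\Omega:\delta(x)\le r\}|\le Cr$, and this bound persists for $r>d$. Hence
$$\eps^{-1}\int_\Omega\tilde g(\delta/\eps)dx\le C\int_0^\infty\tilde g(r)dr$$
for every nonincreasing $\tilde g\ge0$. Apply this to $g\one_{(0,1/R)}$ and to
$\min\{g,g(R)\}$. It follows that the regions $\delta<\eps/R$ and $\delta>R\eps$ contribute an
amount which tends to $0$ as $R\to\infty$, uniformly in $\eps$.

It remains to treat $\tilde f_\eps:=f_\eps\one_{\{1/R\le\delta/\eps\le R\}}$, extended by zero
to $\RR^m$. Put $A=R+1$. By Fubini's theorem,
$$
\frac1\eps\int_\Omega\tilde f_\eps\,dx=\int_{\partial\Omega}\int_{|z|<A}
\frac{\tilde f_\eps(y+\eps z)}{\eps^{-n}\sigma(\partial\Omega\cap B(y+\eps z,A\eps))}
\,dz\,d\sigma(y)\,.
$$
The numerator is bounded by $g(1/R)$. Where it is nonzero, the denominator is at least $c$,
provided $\eps\le d$. By Lemma \ref{lem-3.1}, the integrand converges almost everywhere to
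$$\one_{[1/R,R]}(r)\,f(y,r)\big/\{\omega_n(A^2-r^2)^{n/2}\},\quad\text{where}\quad r=z\cdot N\,.$$
The denominator here is the area of the slice $\{|z|<A,\ z\cdot N=r\}$. By dominated
convergence the limit is $\int_{\partial\Omega}\int_{1/R}^Rf(y,r)\,dr\,d\sigma$. Let
$R\to\infty$.
\end{proof}

We apply Equation (\ref{eqn-2.b}) in the $2m$ coordinate directions to see that
$$q(x,t)+u(x,t)\le4m\,e^{-\delta(x)^2/(4mt)}\,.$$
Let $\eps=\sqrt t$ and $\operatorname{Re}(\alpha)<1$. Then Lemma \ref{lem-3.2} applies to
$f_\eps=F\cdot(\delta/\eps)^{-\alpha}q(\cdot,\eps^2)$, with limit
$f(y,r)=F(y)r^{-\alpha}e^{-r^2}$. Since $\int_0^\infty r^{-\alpha}e^{-r^2}dr=\kappa_\alpha$, we
obtain Equation (\ref{eqn-1.d}). This proves Assertions (2) and (3). The choice
$f_\eps=u(\cdot,\eps^2)$ proves Assertion (6).

Finally, fix $\gamma>0$, let $\eps=\lambda^{-1/2}$, and put
$$
f_\eps(x):=L_{\gamma,m}-\eps^m\sum_i(1-\eps^2\lambda_i)_+^\gamma|\phi_i(x)|^2\,.
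$$
Frank and Larson \cite[Theorem 2.1 and Proposition 2.2]{FL} have shown that on every open set
$$|f_\eps(x)|\le C(\gamma,m)\,(1+\delta(x)/\eps)^{-1-\gamma}\,.$$
Consider the measure on $[0,\infty)$ with mass $\eps^m|\phi_i(x)|^2$ at $\eps^2\lambda_i$. Its
Laplace transform is $(4\pi s)^{-m/2}\{1-q(x,s\eps^2)\}$. For $x=y+\eps z$ with $r>0$, Lemma
\ref{lem-3.1} shows that this converges for each $s>0$ to the corresponding transform for a
half space. By the continuity theorem for Laplace transforms, the measures converge vaguely.
So $f_\eps(x)$ converges to the value $f(r)$ of the same expression for a half space, at
$\eps=1$ and at distance $r$ from the boundary. Lemma \ref{lem-3.2} now gives Equation
(\ref{eqn-1.c}) with $\int_0^\infty f(r)dr$ in place of $\frac14L_{\gamma,n}$. Taking the
Laplace transform and comparing with Assertion (2) shows that these two constants agree. This
proves Assertions (4) and (5).\qed

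\section{The proof of Theorem \ref{thm-1.6}}\label{sect-4}
We follow the scheme used for the Green function in \cite{DM}: pass to a limiting domain, show
that its distance function is smooth, and deduce convexity. We first check that the heat
kernel passes to the limit. The next estimate is standard; we include a proof for
completeness.

\begin{lemma}\label{lem-4.1}
There is a nondecreasing function $\varrho$, depending only on $m$ and $C_0$, with
$\varrho(0+)=0$, so that for admissible $\Omega$,
$$1-u(x,t)\le\varrho(\delta(x)/\sqrt t)\quad\text{for}\quad x\in\Omega,\ 0<t\le d^2\,.$$
\end{lemma}

\begin{proof}
Let $y\in\partial\Omega$ and $|z-y|\le r\le d$. Let $\mu$ be the restriction of $\sigma$ to
$\partial\Omega\cap B(y,r)$. Ahlfors regularity shows that $\int_0^{r^2}G_s*\mu\,ds$ is at
most $Cr$ everywhere, and that $\int_{r^2/2}^{r^2}(G_s*\mu)(z)ds\ge C^{-1}r$. We smooth $\mu$
and use the strong Markov property as in Lemma \ref{lem-2.3} (2). This shows that $z+W$ meets
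$\partial\Omega$ by time $r^2$ with probability at least $c_1=c_1(m,C_0)>0$.

Now fix $A\ge2$ and $J\in\mathbb N$, and put $r_j=A^j\delta(x)$. Suppose that $2r_J^2\le t$.
Run $x+W$ through consecutive time intervals of lengths $r_0^2,\dots,r_{J-1}^2$. By
Chebyshev's inequality, the path is within $r_j$ of $\partial\Omega$ at the start of the
interval of length $r_j^2$, except with probability $16m/A^2$. The Markov property gives
$1-u(x,t)\le(1-c_1)^J+16mJ/A^2$. This is as small as we please if we choose first $J$ and then
$A$ large.
\end{proof}

\begin{lemma}\label{lem-4.2}
Let $\Omega_k$ be admissible with a common constant $C_0$ and with diameters tending to
infinity. Suppose that $\delta_k\to\delta_\infty$ locally uniformly on $\RR^m$, and put
$\Omega_\infty=\{\delta_\infty>0\}$. Let $x\in\Omega_\infty$.
\begin{enumerate}
\item If $t_k\to t>0$, then $q_k(x,t_k)\to q_\infty(x,t)$.
\item $q_\infty(x,t)\to1$ as $t\to\infty$.
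\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\delta_\infty$ is the distance to the complement of $\Omega_\infty$. If the loop
$x+\sqrt t\,b$ lies in $\Omega_\infty$, then $x+\sqrt{t_k}\,b$ lies in $\Omega_k$ for large
$k$. Hence $\limsup q_k(x,t_k)\le q_\infty(x,t)$.

Let $0<\theta<\frac12$ and $\rho>0$. Let $\mathcal E_\theta$ be the event that
$x+\sqrt t\,b$ leaves $\Omega_\infty$ by time $1-2\theta$. On this event, for all large $k$,
the loop $x+\sqrt{t_k}\,b$ enters $\{\delta_k\le\rho\}$ by time $1-2\theta$. The law of $b$ on
$[0,1-\theta]$ has density at most $\theta^{-m/2}$ with respect to the law of $W$. By the
strong Markov property and Lemma \ref{lem-4.1}, the probability of entering
$\{\delta_k\le\rho\}$ by time $1-2\theta$ and yet staying in $\Omega_k$ is at most
$\theta^{-m/2}\varrho(\rho/\sqrt{\theta t_k})$. Let $k\to\infty$ and then $\rho\downarrow0$ to
see that $\liminf q_k(x,t_k)\ge\PP(\mathcal E_\theta)$. As $\theta\downarrow0$, the right side
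tends to $q_\infty(x,t)$. This proves Assertion (1).

The same density bound on $[0,\frac12]$ gives
$1-q_k(x,t)\le2^{m/2}\{1-u_k(x,t/2)\}$. Assertion (2) follows from Assertion (1) and Lemma
\ref{lem-4.1}.
\end{proof}

\begin{lemma}\label{lem-4.3}
Let $\Omega$ be a proper open subset of $\RR^m$ on which $h_\Phi$ vanishes for some $\Phi$.
Suppose that $q(x,t)\to1$ as $t\to\infty$ for each $x\in\Omega$. Then each component $U$ of
$\Omega$ is a half space.
\end{lemma}

\begin{proof}
The function $q$ is smooth in $x$ and real analytic in $t$. So $\Phi$ extends analytically to
$(0,\infty)$, and $q(x,t)=\Phi(t/\delta(x)^2)$ for all $x\in U$ and $t>0$. Since $\Phi(0+)=0$
and $\Phi(\infty)=1$, there is $s_0$ with $\Phi^\prime(s_0)\ne0$. Given $x_0\in U$, fix
$t=s_0\delta(x_0)^2$ and invert $\Phi$ near $s_0$. This shows that $\delta$ is smooth near
$x_0$. On $U$, the function $\delta$ is the distance to $K:=\RR^m\setminus U$. Thus every
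point has a unique nearest point in $K$. By the theorem of Bunt and Motzkin, $K$ is convex.

If $\dim K\le m-2$, then the loop almost surely misses $K$ and $q=0$, which is false. If
$\dim K=m-1$, let $y$ be a point of the relative interior of $K$. If $\dim K=m$, let $y$ be a
boundary point with a unique supporting hyperplane. In both cases, let $N$ be the outward unit
normal of a supporting hyperplane at $y$, so that $\delta(y+\eps N)=\eps$. As
$\eps\downarrow0$, the sets $(K-y)/\eps$ increase. Their union lies in $\{z\cdot N\le0\}$ and
contains either $\{z\cdot N=0\}$ or $\{z\cdot N<0\}$. Equations (\ref{eqn-2.a}) and
(\ref{eqn-2.b}) give
$$\Phi(s)=\lim_{\eps\downarrow0}q(y+\eps N,s\eps^2)=e^{-1/s}\,.$$

The half space $H=\{z:(z-y)\cdot N>0\}$ is contained in $U$. We have just shown that a loop
based at $y+N$ is as likely to stay in $H$ as to stay in $U$. If $U\ne H$, then $U$, being
open and connected, contains a closed path based at $y+N$ which leaves $\overline H$. The loop
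stays uniformly close to this path with positive probability, which is a contradiction.
\end{proof}

We now recall the criteria for uniform rectifiability. Let $E=\partial\Omega$ be Ahlfors
regular. A set $\mathcal A\subset E\times(0,d)$ is a {\it Carleson set} if
$$
\int_0^R\int_{E\cap B(y_0,R)}\one_{\mathcal A}(y,r)\,d\sigma(y)\frac{dr}r\le CR^n
\quad\text{for}\quad y_0\in E,\ R>0\,.
$$
Say that a set $P$ is {\it $\eta$-close} to $E$ at $(y,r)$ if every point of $E\cap B(y,r)$ is
within $\eta r$ of $P$, and every point of $P\cap B(y,r)$ is within $\eta r$ of $E$. Let
$\mathcal F_\eta$ be the set of pairs $(y,r)$ at which no hyperplane is $\eta$-close. Let
$\mathcal U_\eta$ be the set of pairs at which no union of hyperplanes is $\eta$-close. David
and Semmes \cite[Theorem I.2.4 and Proposition II.3.18]{DS} proved that if $E$ is uniformly
rectifiable, then every $\mathcal F_\eta$ is a Carleson set, and that if every
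$\mathcal U_\eta$ is a Carleson set, then $E$ is uniformly rectifiable.

\begin{proof}[Proof that (1) implies (2)]
Let $\Phi(s)=e^{-1/s}$ and fix $\eta>0$. We claim that there is $\Lambda\ge1$ with the
following property: if $h_\Phi(x)>\eta$ and $2\Lambda\delta(x)<d$, then
\begin{equation}\label{eqn-4.a}
\{E\cap B(x,2\delta(x))\}\times[\Lambda\delta(x),2\Lambda\delta(x)]
\subset\mathcal F_{1/\Lambda^2}\,.
\end{equation}
Suppose not. Take counterexamples with $\Lambda\to\infty$, and translate and rescale so that
$x=0$ and $\delta(x)=1$. Along a subsequence, the functions $\delta_k$ converge locally
uniformly and the boundaries converge locally to a hyperplane at distance $1$ from $0$. The
component of $\Omega_\infty$ containing $0$ is then a half space. Lemma \ref{lem-4.2} (1)
shows that $h_\Phi(0)\to0$. This contradiction proves the claim.

The set on the left of Equation (\ref{eqn-4.a}) has measure at least $C^{-1}\delta(x)^n$ with
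respect to $d\sigma\,dr/r$. The points $x$ whose set contains a given pair $(y,r)$ satisfy
$|x-y|<2r/\Lambda$ and $\delta(x)\ge r/(2\Lambda)$. So the integral of $\delta^{-m}$ over
these points is bounded by a constant. By Fubini's theorem, the points with $2\Lambda\delta<d$
contribute to Equation (\ref{eqn-1.e}) at most
$$
C\int_0^{2\Lambda R}\int_{E\cap B(y,3R)}\one_{\mathcal F_{1/\Lambda^2}}\,d\sigma\frac{dr}r
\le C_\eta R^n\,.
$$
The remaining points contribute at most $2\Lambda d^{-1}|\Omega\cap B(y,R)|\le C_\eta R^n$.
\end{proof}

That (2) implies (3) is clear.

\begin{proof}[Proof that (3) implies (1)]
Let $\Phi$ be a boundary profile. For $\Lambda\ge1$, let $\mathcal G_\Lambda$ consist of the
pairs $(y,r)\in E\times(0,d)$ for which either $r\ge d/\Lambda$ or
\begin{equation}\label{eqn-4.b}
\left|\{x\in B(y,\Lambda r):\delta(x)>r/\Lambda,\ h_\Phi(x)>1/\Lambda\}\right|>r^m/\Lambda\,.
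\end{equation}
The pairs of the first kind form a Carleson set. For a fixed $x$ we have
$$
\int_{\delta(x)/\Lambda}^{\Lambda\delta(x)}\sigma(E\cap B(x,\Lambda r))\frac{dr}{r^{m+1}}
\le\frac{C(\Lambda)}{\delta(x)}\,.
$$
Chebyshev's inequality, Fubini's theorem and Equation (\ref{eqn-1.e}) therefore show that the
pairs of the second kind also form a Carleson set. So it suffices to prove that for each
$\eta>0$ there is $\Lambda$ with $\mathcal U_\eta\subset\mathcal G_\Lambda$.

Suppose instead that $(y_k,r_k)\in\mathcal U_\eta\setminus\mathcal G_k$ for all $k$. Put
$\Omega_k=(\Omega-y_k)/r_k$. The diameters of these sets tend to infinity. Pass to a
subsequence along which $\delta_k\to\delta_\infty$ and
$\dist(\cdot,\partial\Omega_k)\to\dist(\cdot,E_\infty)$ locally uniformly, where $E_\infty$ is
closed. Then $E_\infty=\partial\Omega_\infty$. Indeed, $\delta_\infty$ vanishes on $E_\infty$,
and the corkscrew condition puts $E_\infty$ in the closure of $\Omega_\infty$. Conversely, a
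ball centered on $\partial\Omega_\infty$ meets both $\Omega_k$ and its complement for large
$k$, and so it meets $\partial\Omega_k$.

Because Equation (\ref{eqn-4.b}) fails with $\Lambda=k$, the functions $h_\Phi$ of the sets
$\Omega_k$ tend to $0$ in measure on compact subsets of $\Omega_\infty$. By Lemma
\ref{lem-4.2} (1) and continuity, $h_\Phi$ vanishes identically for $\Omega_\infty$. By Lemmas
\ref{lem-4.2} (2) and \ref{lem-4.3}, the components of $\Omega_\infty$ are half spaces. They
are disjoint, so there are at most two. Thus $E_\infty$ is a union of hyperplanes. For large
$k$ it is $\eta$-close to $\partial\Omega_k$ at $(0,1)$. This contradicts
$(y_k,r_k)\in\mathcal U_\eta$.
\end{proof}

\end{document}
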